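# Multimarginal optimal transport in nearly linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Optimal transport between $k\ge 3$ distributions on $n$ points is solved to high accuracy in time nearly linear in the size $n^k$ of the cost tensor. Earlier algorithms lose either a factor of $\sqrt n$ or a polynomial in the inverse error.

## 1 Introduction

Fix sizes $n_1,\dots,n_k\ge2$ and let $\mathcal I=[n_1]\times\dots\times[n_k]$. The $j$th **marginal** $\mu_j(X)\in\mathbb R^{n_j}$ of a tensor $X\in\mathbb R^{\mathcal I}$ is obtained by summing over all indices except the $j$th. The input to the **multimarginal optimal transport problem** consists of probability vectors $p_j\in\mathbb R^{n_j}$ and a nonnegative cost tensor $C\in\mathbb R^{\mathcal I}$. The task is to

$$\text{minimize }\langle C,X\rangle\ \text{ over } X\ge0\ \text{ s.t. }\ \mu_j(X)=p_j\text{ for all } j\in[k].\tag{T}$$

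We write $\mathrm{OPT}$ for the optimal value, $m=\prod_j n_j$ for the input size, and $d=\sum_j n_j$ for the number of equations. A feasible $X$ is a **coupling**. A coupling of cost at most $\mathrm{OPT}+\delta$ is a **$\delta$-additive approximation**. The notation $\tilde O(\cdot)$ hides factors polylogarithmic in $m$ and $\|C\|_\infty/\delta$. Since $k\le\log_2m$, it also hides powers of $k$. In the discussion below, all $n_j$ equal $n$.

The case $k=2$ is ordinary optimal transport. Larger $k$ arises for Wasserstein barycenters [1], matching for teams and density functional theory; see [19] for a survey.

For $k=2$, the question of nearly linear time is settled. Altschuler, Weed and Rigollet [4] achieved it with a polynomial dependence on $\|C\|_\infty/\delta$. Quanrud [21] and Blanchet, Jambulapati, Kent and Sidford [7] obtained $\tilde O(n^2\|C\|_\infty/\delta)$ through packing linear programs (LPs). Van den Brand et al. [9] then made the dependence on the error polylogarithmic, using the fact that the problem is a minimum cost flow.

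For $k\ge3$, (T) is not a minimum cost flow LP [18], and there has been a choice between speed and accuracy. Lin, Ho, Cuturi and Jordan [18] obtain $\tilde O(n^k(\|C\|_\infty/\delta)^2)$ time with a Sinkhorn-type method. The packing reduction of [21] carries over and gives $\tilde O(n^k\|C\|_\infty/\delta)$. At high accuracy, the best bound we know of comes from general linear programming.

**Theorem 1** (Lee and Sidford [15, 16])**.** *For $k\ge3$, a $\delta$-additive approximation to (T) can be found in $\tilde O(n^{k+1/2})$ randomized time.*

### 1.1 Results

We show that nearly linear time and high accuracy can be had together. Let $\omega<2.38$ be an exponent for matrix multiplication. Running times count arithmetic operations on real numbers.

**Theorem 2.** *With high probability, a $\delta$-additive approximation to (T) can be computed*

1. *sequentially in $\tilde O(m+d^{\omega+1/2})$ time, and*
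2. *in parallel with the same total work and $\tilde O(\sqrt d)$ depth.*

*In particular, for any number $k\ge3$ of marginals on $n$ points each, the running time is $\tilde O(n^k)$.*

Fast matrix multiplication is needed for the last bound only when $k=3$. The theorem follows from a solver for a class of LPs with $d$ variables and many constraints, which we call *difference LPs* (Theorem 9). The dual of (T) is essentially of this kind. The solver has two parts.

The first part is an interior point method with $\tilde O(\sqrt d)$ iterations. Its state is an explicit ellipsoid, and an iteration is one stochastic gradient step on the center and shape of the ellipsoid together. The weight of a constraint is a closed-form function of the ellipsoid. A step needs only $\tilde O(d^2)$ constraints, sampled with probabilities roughly proportional to their weights. No primal solution is maintained, and no linear system is solved until the end.

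The second part keeps the sampling probabilities current. Over the whole run, the average constraint changes significantly only polylogarithmically many times, but these changes must be found without scanning the tensor. We cut each tuple of $\mathcal I$ into two halves and regard it as an edge between them. The left side of its constraint is then a difference of two vertex values, in a graph with only $O(\sqrt{md})$ vertices. This does not make (T) a flow problem, because the vertex values are linearly dependent. It is nevertheless enough to detect the changes with an expander decomposition.

An important special case is that of **pairwise costs**, $C_{\mathbf i}=\sum_{j<l}c_{jl}(i_j,i_l)$. For example, the 2-Wasserstein barycenter of $k$ distributions on points $x_{j,i}\in\mathbb R^D$, with weights $\lambda_j$ and unrestricted support, is the case $c_{jl}=\lambda_j\lambda_l\|x_{j,i_j}-x_{l,i_l}\|^2$ [1]. For $k\ge3$, Theorem 2 computes it to high accuracy, represented as a coupling, in $\tilde O(n^k+n^2D)$ time.

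Pairwise costs have descriptions of size $O(k^2n^2)$, so one might hope to beat $n^k$ for them. For general pairwise costs, we show that this would beat $n^k$ for detecting a negative $k$-clique (Theorem 11).

### 1.2 Additional background

The closest work is that of van den Brand et al. [8, 9, 10], from which we take two ideas. One is that slacks along a weighted central path change rarely on average. The other is that expander decompositions detect large potential differences in a graph. Their bounds are nearly linear for flows in dense graphs and for tall dense LPs. For the sparse LP (T), their general bound $\tilde O(md+d^{2.5})$ gives $\tilde O(n^{k+1})$.

Our weights are regularized Lewis weights, whose use to obtain $\tilde O(\sqrt d)$ iterations is due to Lee and Sidford [15]. Apers and Gribling [5] run a quantum interior point method from estimated gradients and Hessians of such barriers. Treating the ellipsoid as a variable lets us avoid computing Lewis weights or leverage scores, and gives a short self-contained analysis.

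Packing LP solvers continue to improve, most recently to parallel depth $\tilde O(1/\varepsilon)$ [14], but their dependence on the error is polynomial. Almost-linear time minimum cost flow [13] does not apply for $k\ge3$. Altschuler and Boix-Adserà [2, 3] study which implicitly given costs admit algorithms polynomial in $n$ and $k$.

### 1.3 Organization

Section 2 analyzes one step of the interior point method. Section 3 gives the data structure that tracks the constraints. Section 4 combines them into an LP solver, and Section 5 applies it to prove Theorem 2. Section 6 contains the reduction for pairwise costs.

## 2 Centered ellipsoids

In Sections 2–4 we consider an LP

$$\text{maximize }\langle b,y\rangle\ \text{ over } y\in\mathbb R^d\ \text{ s.t. }\ \langle a_i,y\rangle\le c_i\text{ for all } i\in[m].\tag{L}$$

For $R\ge1$, it is **$R$-bounded** if

- the first $d$ constraints are the sign constraints $-y_j\le0$,
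- all other constraints have $1\le c_i\le R$, and
- $b$, all $a_i$ and all feasible $y$ have Euclidean norm at most $R$.

A **$\delta$-solution** is a feasible $y$ together with a vector $x\ge0$ such that $\sum_ix_ia_i=b$ and $\langle c,x\rangle-\langle b,y\rangle\le\delta$. We assume throughout that (L) is $R$-bounded and $\delta\le1$. In these sections $\tilde O(\cdot)$ hides factors polylogarithmic in $mR/\delta$.

Let $\nu=d/m$ and $q=\lceil\log_2m\rceil+1$. For $\ell\ge0$ define

$$w(\ell)=\nu+\ell^q,\qquad \alpha(\ell)=\nu+\ell\,w(\ell).$$

Treating $\ell\ge1/2$ and $\ell<1/2$ separately, and using $2^{-q}\le\nu$ in the second case, one gets

$$0\le w'\le2q\,w,\qquad 0\le w''\le4q^2w,\qquad \alpha\ge w/2.\tag{1}$$

A **state** is a pair $(y,B)$, where $y$ is strictly feasible and $B\in\mathbb R^{d\times d}$ is invertible. It represents the ellipsoid $\{y+Bu:\|u\|\le1\}$. For a state, put

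$$s_i=c_i-\langle a_i,y\rangle,\quad v_i=B^\top a_i/s_i,\quad \ell_i=\|v_i\|^2,\quad w_i=w(\ell_i),\quad \alpha_i=\alpha(\ell_i).$$

Given an objective $h\in\mathbb R^d$, let

$$r=\sum_i\alpha_iv_i-B^\top h,\qquad H=\sum_iw_iv_iv_i^\top,\qquad F=(r,\;H-I).$$

Pairs of a vector and a symmetric matrix carry the Euclidean norm $\|(u,E)\|^2=\|u\|^2+\|E\|_F^2$. The state is **centered for $h$** if $\|F\|\le1/100$. In that case $\frac12I\preceq H\preceq2I$.

**Lemma 3.** *A state centered for $h$ has the following properties.*

1. *$\ell_i\le2$ and $\alpha_i\le3w_i$ for all $i$, and $\sum_iw_i\le6d$.*
2. *For all reals $t_i$, both $\|\sum_iw_it_iv_i\|^2$ and $\|\sum_iw_it_iv_iv_i^\top\|_F^2$ are at most $4\sum_iw_it_i^2$.*
3. *$\|B^\top h\|\le15\sqrt d$, and $B$ has operator norm at most $2R$.*

*Proof.* (1) From $w_iv_iv_i^\top\preceq2I$ we get $\ell_i^{q+1}\le2$. Hence $\ell_i\le2$ and $\alpha_i\le3w_i$. Also $\sum_iw_i\le2\sum_i\alpha_i=2(d+\operatorname{tr}H)\le6d$.

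(2) For a unit vector $u$ we have $\sum_iw_i\langle u,v_i\rangle^2\le2$. For a symmetric $E$ with $\|E\|_F=1$ we have
$$\sum_iw_i(v_i^\top Ev_i)^2\le2\sum_iw_i\|Ev_i\|^2=2\operatorname{tr}(EHE)\le4.$$
Take the inner product of the two sums with $u$ and $E$ respectively, and apply Cauchy–Schwarz.

(3) By parts 1 and 2, $\|\sum_i\alpha_iv_i\|^2\le4\cdot9\cdot6d$, which gives the first bound. If $\|u\|\le1/2$ then $|\langle v_i,u\rangle|\le1$ for all $i$. So both points $y\pm Bu$ are feasible, and $\|Bu\|\le R$. ∎

A centered state yields exact multipliers for its objective.

**Lemma 4.** *In a state centered for $h$, the numbers $\hat\alpha_i=\alpha_i-w_i\langle v_i,H^{-1}r\rangle$ satisfy*
$$\hat\alpha_i\ge\nu/4,\qquad\sum_i\hat\alpha_i\le24d,\qquad\sum_i\frac{\hat\alpha_i}{s_i}\,a_i=h.$$

*Proof.* We have $|\langle v_i,H^{-1}r\rangle|\le1/4$, so $w_i/4\le\hat\alpha_i\le4w_i$. This gives the two inequalities. Moreover $\sum_i\hat\alpha_iv_i=\sum_i\alpha_iv_i-r=B^\top h$, and $B$ is invertible. ∎

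The **step** $z=(u,E)$, with $E$ symmetric, replaces the state by
$$y^+=y+Bu,\qquad B^+=B(I+E).$$
Write a state as the $d\times(d+1)$ matrix $Z=[\,y\ \ B\,]$. The **movement** of constraint $i$ in the step is

$$\xi_i=\frac{\|(Z^+-Z)^\top a_i\|}{s_i}=\big(\langle u,v_i\rangle^2+\|Ev_i\|^2\big)^{1/2}.$$

The next lemma shows that stepping against an estimate of $F$ improves centrality, and moves the average constraint very little.

**Lemma 5.** *There is an absolute constant $\kappa>0$ such that the following holds with $\eta=\kappa/q^2$. Suppose the state is centered for $h$ and $\|\hat F-F\|\le\eta$. Then the step $z=-\eta\hat F$ produces a state, and*
$$\|F^+\|\le\frac1{100}-\frac\eta{2000},\qquad\sum_i\xi_i\le\frac m{\sqrt d}.$$

*Proof.* All implied constants are absolute and independent of $\kappa\le1/100$. For any $z=(u,E)$, we have $\sum_iw_i\xi_i^2=u^\top Hu+\operatorname{tr}(EHE)$. Therefore

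$$\xi_i\le\sqrt2\,\|z\|,\qquad\tfrac12\|z\|^2\le\sum_iw_i\xi_i^2\le2\|z\|^2.\tag{2}$$

Our step has $\|z\|\le\eta/50$. Since $w_i\ge\nu$, Cauchy–Schwarz gives $\sum_i\xi_i\le\sqrt{2m/\nu}\,\|z\|\le m/\sqrt d$.

*Linearization.* Let
$$\lambda_i=\langle u,v_i\rangle,\qquad e_i=v_i^\top Ev_i,\qquad\zeta_i=e_i+\ell_i\lambda_i.$$
All three are $O(\xi_i)$. We have $s_i^+=(1-\lambda_i)s_i>0$, and $I+E$ is invertible, so the result is a state. Its vectors are $v_i^+=(I+E)v_i/(1-\lambda_i)$. Hence $\ell_i^+=\ell_i+2\zeta_i+O(\xi_i^2)$, and

$$r^+=(I+E)\Big(\sum_i\frac{\alpha(\ell_i^+)}{1-\lambda_i}v_i-B^\top h\Big),\qquad H^+=(I+E)\Big(\sum_i\frac{w(\ell_i^+)}{(1-\lambda_i)^2}v_iv_i^\top\Big)(I+E).$$

We have $|\ell_i^+-\ell_i|=O(1/q)$. By (1), between $\ell_i$ and $\ell_i^+$ the function $w$ is $O(w_i)$, the first derivatives of $w$ and $\alpha$ are $O(qw_i)$, and the second derivatives are $O(q^2w_i)$. Write $w_i',\alpha_i'$ for the derivatives at $\ell_i$. Taylor's theorem gives

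$$\frac{\alpha(\ell_i^+)}{1-\lambda_i}=\alpha_i+(2\alpha_i'\zeta_i+\alpha_i\lambda_i)+O(q^2w_i\xi_i^2),$$

$$\frac{w(\ell_i^+)}{(1-\lambda_i)^2}=w_i+(2w_i'\zeta_i+2w_i\lambda_i)+O(q^2w_i\xi_i^2).$$

Define the linear map

$$Jz=\Big(\sum_i(2\alpha_i'\zeta_i+\alpha_i\lambda_i)v_i,\ \ \sum_i(2w_i'\zeta_i+2w_i\lambda_i)v_iv_i^\top+EH+HE\Big).$$

The coefficients in these two sums are $O(qw_i\xi_i)$. By Lemma 3(2) and (2), both sums have norm $O(q\|z\|)$, and so $\|J\|=O(q)$. In the same way, the Taylor remainders contribute $O\big(q^2(\sum_iw_i\xi_i^4)^{1/2}\big)=O(q^2\|z\|^2)$. Multiplying out the factors $I+E$, we obtain

$$\|F^+-F-Jz\|\le\|Er\|+O(q^2\|z\|^2).\tag{3}$$

*Positivity of $J$.* Substitute $\alpha_i'=w_i+\ell_iw_i'$ and $\operatorname{tr}(EHE)=\sum_iw_i\|Ev_i\|^2$. For every $z$,

$$\langle z,Jz\rangle=\sum_i\Big[2w_i'\zeta_i^2+\nu\lambda_i^2+w_i\big(2\|Ev_i\|^2+4e_i\lambda_i+3\ell_i\lambda_i^2\big)\Big].$$

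Since $|e_i|\le\sqrt{\ell_i}\,\|Ev_i\|$, we have $4|e_i\lambda_i|\le\frac53\|Ev_i\|^2+\frac{12}5\ell_i\lambda_i^2$. With (1) and (2), this gives

$$\langle z,Jz\rangle\ge\frac13\sum_i\big(\alpha_i\lambda_i^2+w_i\|Ev_i\|^2\big)\ge\frac16\sum_iw_i\xi_i^2\ge\frac1{12}\|z\|^2.$$

*Contraction.* Expanding the square, $\|F-\eta JF\|\le(1-\eta/12+O(q^2\eta^2))\|F\|$. For our step, $\|Jz+\eta JF\|=O(q\eta^2)$ and $\|Er\|\le\frac\eta{50}\cdot\frac1{100}$. By (3),

$$\|F^+\|\le\frac1{100}\Big(1-\frac\eta{12}+\frac\eta{50}\Big)+O(\kappa)\,\eta.$$

As $\frac1{12}-\frac1{50}>\frac1{20}$, the claim follows for small enough $\kappa$. ∎

## 3 Tracking the constraints

We call (L) a **difference LP** with $N$ vertices and sparsity $k$ if it is given in the following form. There is a simple graph on $N$ vertices whose edges are the constraints. Each vertex $v$ has a vector $f_v\in\mathbb R^d$ with at most $k$ nonzeros. Each constraint $i$, with endpoints $u,v$ in a given order, has $a_i=f_u-f_v$.

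We use two facts about expanders. The volume $\operatorname{vol}(S)$ of a vertex set is the sum of its degrees. A graph has **conductance** at least $\phi$ if every set $S$ with at most half of the total volume has at least $\phi\operatorname{vol}(S)$ edges leaving it.

**Lemma 6** (Saranurak and Wang [22]; in parallel, Chen, Meierhans, Probst Gutenberg and Saranurak [12])**.** *For some $\phi=1/\operatorname{polylog}(m)$, the edges of a graph with $m'\le m$ edges can be partitioned into subgraphs, in expected work $\tilde O(m')$ and polylogarithmic depth, as follows. Each vertex lies in $O(\log m)$ subgraphs. The expected number of edges in subgraphs of conductance below $\phi$ is $O(\log m)$.*

The cited algorithms partition the vertices, cutting at most half of the edges, so that with high probability every part has conductance at least $\phi$. The stated form follows by recursing on the cut edges.

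**Lemma 7** (Leighton and Rao [17])**.** *Let $(V,\mathcal E)$ have conductance at least $\phi$ and at most $m$ edges. For every pseudometric $\rho$ on $V$,*
$$\sum_{u,v\in V}\frac{\deg(u)\deg(v)}{\operatorname{vol}(V)}\,\rho(u,v)\le O\Big(\frac{\log (2m)}\phi\Big)\sum_{uv\in\mathcal E}\rho(u,v).$$

This is the dual form of the fact that the demands on the left can be routed with congestion $O(\log (2m)/\phi)$.

Now suppose that states $Z_0,\dots,Z_T$ of a difference LP arrive one at a time. Each may depend on all earlier random choices. Let $s_i(t)$ be the slacks at time $t$, let $\xi_i(t)$ be the movements from $Z_t$ to $Z_{t+1}$, and let $\Xi=\sum_{i,t}\xi_i(t)$. Assume that $T$, the slacks and the inverse slacks are at most $\operatorname{poly}(mR/\delta)$.

Each constraint will carry a time stamp $\tau_i$, initially $0$. To **refresh** a constraint is to set its stamp to the current time.

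**Lemma 8.** *For $\theta\in(0,1)$, there is a data structure that chooses which constraints to refresh so that, with probability at least $9/10$, the following hold.*

1. *After each state $Z_t$ is processed, $\|(Z_t-Z_{\tau_i})^\top a_i\|\le\theta\,s_i(\tau_i)$ for all $i$.*
2. *The total number of refreshes is $K=\tilde O(m+T+\Xi/\theta)$.*
3. *The total work is $\tilde O(kK+T(d^2+kN))$ and the total depth is $\tilde O(T)$.*

*Proof.* The constraints are kept in *batches*. There is at most one batch at each level $0,\dots,\lceil\log_2m\rceil$. Initially all constraints form one batch at the top level. Every constraint is *live* in exactly one batch. When it is evicted from a batch, it stays there as a dead edge until that batch is destroyed.

*Building a batch.* To build a batch at time $\tau$, refresh all its constraints. Group them by the power of two $\sigma$ with $\sigma\le s_i(\tau)<2\sigma$, and apply Lemma 6 to each group. We call the resulting subgraphs *pieces*. A piece never changes, and degrees in a piece count dead edges too.

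*Testing.* When $Z_t$ arrives, draw $L=O(\log(mT))$ new standard Gaussian vectors $g\in\mathbb R^{d+1}$. For each batch, built at time $\tau$ say, and each $g$, compute the vertex values
$$\psi_{t,g}(v)=f_v^\top(Z_t-Z_\tau)\,g.$$
In each piece, with scale $\sigma$, find a degree-weighted median of these values. *Mark* each vertex of the piece whose value differs from the median by more than $\theta\sigma/4$. Marks are permanent. Evict the live edges of the piece at its newly marked vertices.

*Reinsertion.* We use the logarithmic method [6]. Let $S$ be the set of constraints just evicted, if it is nonempty. Find the least $j$ such that $2^j$ is at least $|S|$ plus the number of live constraints at levels up to $j$. Destroy the batches at those levels. Build a batch at level $j$ from their live constraints and $S$.

*Correctness.* For a constraint $i=uv$ in a batch built at time $\tau$, let $\Delta_i(t)=(Z_t-Z_\tau)^\top a_i$. Then $\psi_{t,g}(u)-\psi_{t,g}(v)=\langle\Delta_i(t),g\rangle$. The vectors $g$ are independent of $\Delta_i(t)$. So with probability at least $0.99$, for all times, batches and constraints,

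$$\tfrac12\|\Delta_i(t)\|\le\max_g|\psi_{t,g}(u)-\psi_{t,g}(v)|\le L\,\|\Delta_i(t)\|.\tag{4}$$

Assume (4). If $i$ is still live after the test, both endpoints are within $\theta\sigma/4$ of the median for every $g$. Hence $\|\Delta_i(t)\|\le\theta\sigma$. This proves claim 1.

*Evictions.* Fix a piece $(V,\mathcal E)$ with scale $\sigma$ and conductance at least $\phi$. Define the pseudometric

$$\rho(u,v)=\min\Big\{1,\ \frac4{\theta\sigma}\max_{t,g}|\psi_{t,g}(u)-\psi_{t,g}(v)|\Big\},$$

where the maximum is over all tests in the lifetime of the piece. When $u$ is marked, the vertices at the median or on its other side carry at least half of the volume. All of them are at distance $1$ from $u$. By Lemma 7, the number of evictions from the piece is at most

$$\sum_{u\text{ marked}}\deg(u)\le2\sum_{u,v}\frac{\deg(u)\deg(v)}{\operatorname{vol}(V)}\rho(u,v)\le\tilde O(1)\sum_{uv\in\mathcal E}\rho(u,v).$$

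For an edge $i=uv$, let $M_i$ be the sum of $\xi_i(t)$ over the lifetime of the piece. We claim that $\rho(u,v)\le24LM_i/\theta$. This is trivial if $M_i>1$. Otherwise, the inequality $s_i(t+1)\le(1+\xi_i(t))s_i(t)$ shows that $s_i(t)\le6\sigma$ throughout the lifetime. Then $\|\Delta_i(t)\|\le6\sigma M_i$, and the claim follows from (4).

At any time, a constraint is a live or dead edge of at most one piece per level. Summing over all pieces of conductance at least $\phi$ gives $\tilde O(\Xi/\theta)$ evictions. Lemma 6 is applied $\tilde O(T)$ times, so the other pieces add $\tilde O(T)$ evictions in expectation.

*Refreshes.* By the minimality of $j$, at least half of the constraints in a rebuilt batch were just evicted or come from a lower level. Between two evictions, a constraint rises $O(\log m)$ times. So the total size of all batches is $O(\log m)$ times the sum of $m$ and the number of evictions. With Markov's inequality, this proves claim 2.

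*Work and depth.* Building, evicting and destroying cost $\tilde O(k)$ per member of a batch. For one batch and one $g$, the vertex values cost $O(d^2+kN)$. All current pieces together have $\tilde O(N)$ vertices, so the medians cost $\tilde O(N)$. Apart from Lemma 6, all operations are matrix-vector products, sorting and prefix sums, which have polylogarithmic depth. Markov's inequality, applied to the cost of Lemma 6, gives claim 3. ∎

## 4 Solving difference LPs

**Theorem 9.** *Given an $R$-bounded difference LP with $N$ vertices and sparsity $k$, a $\delta$-solution can be computed with high probability in $\tilde O(\sqrt d)$ depth and total work*
$$\tilde O\Big(k^2m+\sqrt d\,\big(kN+k^2d^2+d^\omega\big)\Big).$$

*Proof.* We maintain an objective $h$ and a state centered for it.

*Initial state.* We start near the vertex $0$. Let $\epsilon=1/(100mR)$. By bisection, find $\ell_0\in(0,1]$ with $|\ell_0w(\ell_0)-1|\le1/(400\sqrt d)$. Set
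$$y_0=\epsilon\mathbf 1,\qquad B_0=\epsilon\sqrt{\ell_0}\,I.$$
The sign constraints contribute $\ell_0w(\ell_0)I$ to $H$. Every other constraint has $s_i\ge1/2$, $\ell_i\le4\epsilon^2R^2$ and $w_i\le2$. Thus
$$\|H-I\|_F\le\frac1{400}+8m\epsilon^2R^2\le\frac1{100}.$$
The state is centered for $h_0=\sum_i\alpha_ia_i/s_i$, which makes $r=0$. Also $\|h_0\|\le\operatorname{poly}(mR)$.

*Path.* An iteration takes the step of Lemma 5 and then changes the objective. The new state remains centered under any change $\Delta h$ with $\|B^\top\Delta h\|\le\eta/2000$. Let
$$\beta=\frac{\eta}{30000\sqrt d},\qquad\gamma=\frac{\eta}{8000R}.$$
By Lemma 3(3), we may multiply $h$ by $1\pm\beta$. We may also exchange one objective of norm at most $\gamma$ for another.

We first multiply $h$ by $1-\beta$ in each iteration until $\|h\|\le\gamma$. We then replace it by $(\gamma/R)b$. Finally we multiply by $1+\beta$ in each iteration until $h=\Lambda b$ with $\Lambda\ge24d/\delta$. This takes $T=\tilde O(\sqrt d)$ iterations, and $\|h\|\le\operatorname{poly}(mR/\delta)$ throughout.

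*Output.* In the last state, let $x_i=\hat\alpha_i/(\Lambda s_i)$. By Lemma 4, $x\ge0$ and $\sum_ix_ia_i=b$, and
$$\langle c,x\rangle-\langle b,y\rangle=\sum_ix_is_i\le24d/\Lambda\le\delta.$$

*Range of the slacks.* Every slack is at most $R+R^2$. In any centered state, Lemma 4 gives
$$\sum_i\hat\alpha_i\frac{s_i(0)}{s_i}=\sum_i\hat\alpha_i+\langle h,y-y_0\rangle\le24d+2R\|h\|.$$
Since $\hat\alpha_i\ge\nu/4$ and $s_i(0)\ge\epsilon$, every slack is at least $1/\operatorname{poly}(mR/\delta)$. So Lemma 8 applies to our sequence of states.

*Stored weights.* Run Lemma 8 with $\theta=1/(2q)$. In each iteration compute $P=BB^\top$. Then $s_i$, $\ell_i=a_i^\top Pa_i/s_i^2$, $w_i$ and $\alpha_i$ can be evaluated for any one constraint in $\tilde O(k^2)$ time. Whenever $i$ is refreshed, store its current weight as $\bar w_i$ in a binary tree of partial sums.

By Lemma 8(1), each of $s_i$ and $\|B^\top a_i\|$ has changed by at most $\theta s_i(\tau_i)$ since the last refresh. Since $\ell_i\le2$, it follows that $\ell_i$ has changed by $O(1/q)$. By (1), $\log w$ is $2q$-Lipschitz. Hence $\bar w_i=\Theta(w_i)$ at all times.

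*Estimating $F$.* Sample $i$ with probability $\pi_i=\bar w_i/\sum_j\bar w_j$, and consider
$$Y=\frac1{\pi_i}\big(\alpha_iv_i,\ w_iv_iv_i^\top\big).$$
Its mean is $F+(B^\top h,I)$. By Lemma 3(1), $\pi_i=\Omega(w_i/d)$, so $\|Y\|=O(d)$ always. The average of $Q$ independent copies therefore has expected error $O(d/\sqrt Q)$ in norm, and changing one copy changes the error by $O(d/Q)$. By McDiarmid's inequality, $Q=\tilde O(d^2)$ copies give error at most $\eta$ with probability at least $1-1/(10T)$. This provides the estimate $\hat F$ for Lemma 5.

The dense vectors $v_i$ are never formed. We accumulate the sampled multiples of the sparse $a_i$ and $a_ia_i^\top$, and multiply by $B^\top$ and $B$ once. So the estimate and the step cost $\tilde O(k^2d^2+d^\omega)$ work and polylogarithmic depth.

*Total cost.* By Lemma 5,
$$\Xi\le Tm/\sqrt d=\tilde O(m).$$
So there are $\tilde O(m)$ refreshes, which cost $\tilde O(k^2m)$ in all. Each iteration costs a further $\tilde O(kN+k^2d^2+d^\omega)$. Computing $h_0$ and the output takes $O(1)$ passes over the constraints, $O(1)$ matrix products and one matrix inversion. The inversion needs $O(d^{\omega+1/2})$ work in polylogarithmic depth [20].

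With probability at least $4/5$, all estimates are accurate and the conclusions of Lemma 8 hold. We abort a run that breaks down or exceeds its budget. A $\delta$-solution can be verified in $O(km)$ work, so $O(\log m)$ independent runs succeed with high probability. ∎

## 5 Reduction to difference LPs

We relax the equations of (T) to covering constraints and charge for surplus mass. The surplus is removed by scaling, and the resulting deficit is filled by a product coupling. This is the repair step of [4, 18, 21].

**Lemma 10.** *Suppose $\|C\|_\infty\le1$. Let $X\ge0$ have total mass $1+e$ and satisfy $\mu_j(X)\ge p_j$ for all $j$. A coupling of cost at most $\langle C,X\rangle+ke$ can be computed in $\tilde O(m)$ work and polylogarithmic depth.*

*Proof.* For $j=1,\dots,k$ in turn, scale down each slice in direction $j$ whose mass exceeds its entry of $p_j$, until the two are equal. The current tensor is always at most $X$, and $\mu_j(X)-p_j$ is nonnegative with sum $e$. So each round removes mass at most $e$.

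The result $Y\le X$ has $\mu_j(Y)\le p_j$ for all $j$, and total mass $1-\sigma$ with $0\le\sigma\le ke$. If $\sigma=0$, it is a coupling. Otherwise add
$$\sigma^{1-k}\bigotimes_{j}\big(p_j-\mu_j(Y)\big).$$
This tensor has marginals $p_j-\mu_j(Y)$ and cost at most $\sigma$. ∎

**Proof of Theorem 2.** Any coupling suffices if $\delta\ge\|C\|_\infty$. Otherwise rescale so that $\|C\|_\infty=1$ and $\delta<1$. Consider the packing LP

$$\text{maximize }\sum_j\langle p_j,y_j\rangle\ \text{ over } y\ge0\ \text{ s.t. }\ \sum_jy_j(i_j)\le C_{\mathbf i}+k\text{ for all }\mathbf i\in\mathcal I.\tag{P}$$

It has $d$ variables and $m+d$ constraints, and it is $R$-bounded for $R=(k+1)\sqrt d$.

We present (P) as a difference LP. Let $l$ be least with $n_1\cdots n_l\ge\sqrt{m/d}$. Then both $n_1\cdots n_l$ and $n_{l+1}\cdots n_k$ are at most $\sqrt{md}$. Let $\mathbf e_{j,i}$ be the unit vector of the variable $y_j(i)$. Create

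- a vertex for each prefix $(i_1,\dots,i_l)$, with vector $\sum_{j\le l}\mathbf e_{j,i_j}$, and
- a vertex for each suffix $(i_{l+1},\dots,i_k)$, with vector $-\sum_{j>l}\mathbf e_{j,i_j}$.

The constraint of $\mathbf i$ is the edge from its prefix to its suffix. The sign constraints form a star on $d+1$ more vertices. The sparsity is at most $k$, and $N=O(\sqrt{md}+d)$. Hence $\sqrt d\,N=O(m+d^2)$, and Theorem 9 finds a $\delta$-solution in $\tilde O(m+d^{\omega+1/2})$ work and $\tilde O(\sqrt d)$ depth.

Let $X$ consist of the multipliers $x_{\mathbf i}$ for $\mathbf i\in\mathcal I$. The multipliers of the sign constraints are nonnegative, so $\mu_j(X)\ge p_j$ for all $j$. Let $1+e$ be the mass of $X$.

Averaging the constraints of (P) over an optimal coupling shows that (P) has value at most $\mathrm{OPT}+k$. Therefore
$$\langle C,X\rangle+k(1+e)\le\mathrm{OPT}+k+\delta.$$
Lemma 10 turns $X$ into a coupling of cost at most $\langle C,X\rangle+ke\le\mathrm{OPT}+\delta$.

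Finally, if all $n_j$ equal $n$ and $k\ge3$, then $d^{\omega+1/2}\le k^3n^3=\tilde O(n^k)$. ∎

## 6 Reduction from negative cliques

In the **negative $k$-clique problem**, one is given a complete $k$-partite graph with $n$ vertices per part and integer edge weights in $[-M,M]$. The question is whether some $k$-clique has negative total weight. For $k=3$, a truly subcubic algorithm for it is equivalent to one for all-pairs shortest paths [23]. Polynomial-time reductions from finding a cheapest tuple to (T) appear in [2]. The following one preserves the exponent.

**Theorem 11.** *Fix $k\ge3$ and $0<\gamma\le1$. Suppose that the value of (T) with pairwise costs and marginals of size $n$ can be estimated within $\delta$ in $\tilde O(n^{k-\gamma})$ time. Then negative $k$-clique can be solved in $n^{k-\gamma}\operatorname{polylog}(nM)$ time.*

*Proof.* Let $\chi(v)\in\mathbb Z_k$ be the part containing the vertex $v$. Let all $k$ marginals be uniform on the $kn$ vertices. For $j<l$ put

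$$c_{jl}(u,v)=\begin{cases}0&\text{if }u=v,\\ \text{the weight of }uv&\text{if }\chi(v)-\chi(u)\equiv l-j\pmod k,\\ k^2M&\text{otherwise.}\end{cases}$$

A tuple $(u_1,\dots,u_k)$ that uses the third case has positive cost. Consider a tuple that does not. Suppose $u_j=u_l$ with $j\ne l$. Any $u_i\ne u_j$ would make $\chi(u_i)-\chi(u_j)$ congruent to both $i-j$ and $i-l$, which is impossible. So the tuple is either constant, with cost $0$, or a $k$-clique, with cost equal to its weight.

If there is no negative clique, then $\mathrm{OPT}\ge0$. Otherwise let $(v_1,\dots,v_k)$ be one, ordered by part. Start from the coupling with mass $1/(kn)$ on each constant tuple. Replace the $k$ constant tuples of $v_1,\dots,v_k$ by the $k$ cyclic shifts of the clique. The marginals do not change, and the cost becomes at most $-1/n$.

An estimate within $\delta=1/(3n)$ distinguishes the two cases. Adding $M$ to every $c_{jl}$ makes the costs nonnegative and shifts the value by a known constant. ∎

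## References

[1] M. Agueh and G. Carlier. Barycenters in the Wasserstein space. *SIAM J. Math. Anal.*, 2011.

[2] J. Altschuler and E. Boix-Adserà. Hardness results for multimarginal optimal transport problems. *Discrete Optimization*, 2021.

[3] J. Altschuler and E. Boix-Adserà. Polynomial-time algorithms for multimarginal optimal transport problems with structure. *Math. Program.*, 2023.

[4] J. Altschuler, J. Weed and P. Rigollet. Near-linear time approximation algorithms for optimal transport via Sinkhorn iteration. NeurIPS 2017.

[5] S. Apers and S. Gribling. Quantum speedups for linear programming via interior point methods. arXiv:2311.03215.

[6] J. Bentley and J. Saxe. Decomposable searching problems I: static-to-dynamic transformation. *J. Algorithms*, 1980.

[7] J. Blanchet, A. Jambulapati, C. Kent and A. Sidford. Towards optimal running times for optimal transport. arXiv:1810.07717.

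[8] J. van den Brand, Y. T. Lee, Y. P. Liu, T. Saranurak, A. Sidford, Z. Song and D. Wang. Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances. STOC 2021.

[9] J. van den Brand, Y. T. Lee, D. Nanongkai, R. Peng, T. Saranurak, A. Sidford, Z. Song and D. Wang. Bipartite matching in nearly-linear time on moderately dense graphs. FOCS 2020.

[10] J. van den Brand, Y. T. Lee, A. Sidford and Z. Song. Solving tall dense linear programs in nearly linear time. STOC 2020.

[12] D. Chen, S. Meierhans, M. Probst Gutenberg and T. Saranurak. Parallel and distributed expander decomposition: simple, fast, and near-optimal. SODA 2025.

[13] L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg and S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.

[14] J. Diakonikolas and G. Kornowski. Nearly-tight oracle complexity of packing and covering linear programs. arXiv:2611.30805.

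[15] Y. T. Lee and A. Sidford. Path finding methods for linear programming. FOCS 2014. See also: Solving linear programs with $\sqrt{\mathrm{rank}}$ linear system solves, arXiv:1910.08033.

[16] Y. T. Lee and A. Sidford. Efficient inverse maintenance and faster algorithms for linear programming. FOCS 2015.

[17] T. Leighton and S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. *J. ACM*, 1999.

[18] T. Lin, N. Ho, M. Cuturi and M. I. Jordan. On the complexity of approximating multimarginal optimal transport. *JMLR*, 2022.

[19] B. Pass. Multi-marginal optimal transport: theory and applications. *ESAIM: M2AN*, 2015.

[20] F. Preparata and D. Sarwate. An improved parallel processor bound in fast matrix inversion. *Inform. Process. Lett.*, 1978.

[21] K. Quanrud. Approximating optimal transport with linear programs. SOSA 2019.

[22] T. Saranurak and D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.

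[23] V. Vassilevska Williams and R. Williams. Subcubic equivalences between path, matrix, and triangle problems. *J. ACM*, 2018.
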